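\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Db}{D^b}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RGamma}{\mathrm{R}\Gamma}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
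\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Phantom subcategories of Fano fourfolds of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the derived category of a smooth Fano variety of Picard rank one can contain a phantom subcategory, and that this happens already in dimension four. The examples are the general Mukai fourfolds of genus seven, that is, the general linear sections of codimension six of the spinor tenfold. Such a fourfold has a full exceptional collection of sixteen vector bundles. We prove that it also has an exceptional collection of length sixteen which is not full, and we identify its orthogonal with Krah's phantom on a blow-up of the plane in ten points. The surface and the fourfold are linked by a finite-dimensional algebra attached to nine points in $\P^3$.
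\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A semiorthogonal decomposition cuts the derived category of a smooth projective variety into admissible subcategories, and it splits the Grothendieck group and the Hochschild homology of the variety accordingly. One would like to use these additive invariants to tell when all the pieces have been found. The obstruction is the existence of \emph{phantoms}, the nonzero admissible subcategories on which both invariants vanish.

The first phantoms came from surfaces of general type and their products \cite{GO,BGKS}. It was then expected that varieties with a full exceptional collection behave better. In particular, Kuznetsov conjectured that on such a variety every exceptional collection of maximal length is full \cite[Conj.~1.10]{KuzICM}. Krah \cite{Krah} disproved this on the blow-up of $\P^2$ in ten general points. More examples on rational surfaces followed \cite{Looming,MXY,Echoes,HLSZ}, and Liu and Shen \cite{LS} found phantoms over an algebra with only three simple modules.

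Phantoms also occur on Fano varieties of every dimension at least four, while the case of Fano threefolds is open \cite[Problem~21]{Problems}. The Fano examples we are aware of inherit a phantom from another variety through a blow-up, a projective bundle or a product. For instance, Krah's surface embeds into $\P^4$ as a Bordiga surface, and the blow-up of $\P^4$ along it is Fano. Constructions of this kind produce varieties of Picard rank at least two. In Picard rank one the closest examples we know are on fake projective planes \cite{GKMS}, which are of general type, and there the subcategories have nonzero Grothendieck groups.

This leaves the question of whether Fano varieties of Picard rank one are free of phantoms. In this paper we show that they are not. Let $\Sigma \subset \P^{15}$ be the spinor tenfold. A smooth section of $\Sigma$ by six hyperplanes is a Fano fourfold of Picard rank one, index two and degree twelve. These sections form one of the families in Mukai's classification \cite{Muk89}, and they are called \emph{Mukai fourfolds of genus seven}.

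\begin{theorem}
\label{thm: main}
Let $X$ be a general Mukai fourfold of genus seven. Then $\Db(X)$ has a full exceptional collection of length sixteen, and it also has a semiorthogonal decomposition
\[
\Db(X) = \langle \mP, G_1, \ldots, G_{16} \rangle
\]
in which $G_1, \ldots, G_{16}$ are exceptional objects and $\mP$ is a phantom. The category $\mP$ is equivalent to Krah's phantom on a blow-up of $\P^2$ in ten points. Conversely, Krah's phantom for ten general points arises in this way from some Mukai fourfold of genus seven.
\end{theorem}

The existence of a full exceptional collection is due to Kuznetsov \cite{KuzHyp}; the new part is the second decomposition. It shows that the fullness conjecture fails even for Fano varieties of Picard rank one. It also determines, up to one, the dimension in which phantoms first appear in this class.

\begin{corollary}
\label{cor: dimension}
The smallest dimension of a smooth Fano variety of Picard rank one whose derived category contains a phantom is three or four.
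\end{corollary}

We do not embed the whole derived category of Krah's surface into $\Db(X)$. Instead we find an admissible subcategory which the two varieties have in common. To a configuration of points in a projective space we attach a finite-dimensional algebra, and we observe that deleting a point, or projecting from a point, replaces its derived category by an admissible subcategory. The algebra of nine general points in $\P^3$ describes the orthogonal to two line bundles on Krah's surface, and this orthogonal still contains the phantom. On the other side, the linear section dual to $X$ consists of twelve points in $\P^5$, and the algebra of these points is the endomorphism algebra of fourteen vector bundles on $X$. It remains to check that projecting the twelve points from two of them, and deleting a third, gives nine points in general position.

Some of these ingredients have precedents. That Krah's phantom fits into a category smaller than the derived category of the surface was observed by Kuznetsov, who, as reported in \cite{LS}, realized it in a category with a full exceptional collection of length three. The rank two bundles that we use on $X$ are known from the work of Iliev and Markushevich \cite{IM} and of Kuznetsov \cite{KuzHyp}. Zero-dimensional linear sections of the spinor tenfold were studied by Petrakiev \cite{Pet}.

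\vspace{\baselineskip}

\textbf{Structure of the paper}.
Section~\ref{sec: preliminaries} collects the results we quote. In Section~\ref{sec: configurations} we introduce the exceptional collections attached to configurations of points and find a phantom for nine points in $\P^3$. In Section~\ref{sec: bundles} we construct such a collection on a Mukai fourfold. The general position statement is proved in Section~\ref{sec: projections}, and the pieces are put together in Section~\ref{sec: phantoms}.

\section{Preliminaries}
\label{sec: preliminaries}

\subsection{Conventions and notation}

The base field is $\CC$. We write $\Db(X)$ for the bounded derived category of coherent sheaves on a smooth projective variety $X$. For a vector space $A$, the points of $\P(A)$ are the lines in $A$. An equality such as $\RHom(F,G) = A$ includes the claim that the left hand side is concentrated in degree zero. A property holds for a \emph{general} point of an irreducible variety if it holds on a nonempty Zariski-open subset.

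\subsection{Exceptional collections and mutations}

In a semiorthogonal decomposition $\langle \mA_1, \ldots, \mA_n \rangle$ there are no morphisms from $\mA_j$ to $\mA_i$ for $j > i$. We denote by $\mA^\perp$ the subcategory of objects $F$ with $\RHom(\mA, F) = 0$. We use the following standard facts \cite{Bondal,BK}.

\begin{enumerate}
\item Each component of a semiorthogonal decomposition of $\Db(X)$ is admissible.
\item A mutation moves a component past its neighbor and replaces it by an equivalent subcategory. The remaining components do not change.
\item If $\Db(X) = \langle \mA, \mB \rangle$, then $\Db(X) = \langle \mB \otimes \omega_X, \mA \rangle$.
\item If an exceptional collection $(F_1, \ldots, F_n)$ is strong, that is, all $\RHom(F_i, F_j)$ are concentrated in degree zero, then the subcategory it generates is equivalent to the bounded derived category of finite-dimensional modules over $\mathrm{End}(\bigoplus F_i)$.
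\end{enumerate}

A \emph{phantom} is a nonzero admissible subcategory $\mP \subset \Db(X)$ with $K_0(\mP) = 0$ and $\mathrm{HH}_\bullet(\mP) = 0$. Both invariants are additive in semiorthogonal decompositions; for Hochschild homology see \cite{KuzHH}. Hence, if $\Db(X)$ has a full exceptional collection of length $n$, the orthogonal to any other exceptional collection of length $n$ is either zero or a phantom.

\subsection{Krah's phantom}

Let $S$ be the blow-up of $\P^2$ in ten distinct points $x_1, \ldots, x_{10}$. Let $h$ be the class of a line, let $e_1, \ldots, e_{10}$ be the exceptional classes, and let $K = -3h + \sum e_i$ be the canonical class. Put
\[
D_i = 2K - e_i, \qquad F = 6K - h.
\]

\begin{theorem}[{\cite[Th.~1.1]{Krah}}]
\label{thm: krah}
If the points $x_1, \ldots, x_{10}$ are general, then
\[
\big( \O_S, \ \O_S(D_1), \ \ldots, \ \O_S(D_{10}), \ \O_S(F), \ \O_S(2F) \big)
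\]
is an exceptional collection which is not full.
\end{theorem}

We denote the right orthogonal to this collection by $\mP_S$ and call it \emph{Krah's phantom}.

\subsection{The spinor tenfold}
\label{ssec: spinor}

We refer to \cite{Muk95,KuzSpinor} for the geometry recalled here. Let $V$ be a ten-dimensional vector space with a nondegenerate quadratic form. Its five-dimensional isotropic subspaces form two families,
\[
\Sigma \subset \P(\Sp) \qquad \text{and} \qquad \Sigma^\vee \subset \P(\Sp^\vee),
\]
where $\Sp$ and $\Sp^\vee$ are the two sixteen-dimensional half-spin representations of $\Spin(V)$. Each is a smooth variety of dimension ten and degree twelve. The Picard group of $\Sigma$ is generated by $\O(1)$, and $\omega_\Sigma \simeq \O(-8)$. The tautological bundle $\mU$ on $\Sigma$ fits into an exact sequence
\begin{equation}
\label{eqn: tautological}
0 \to \mU \to V \otimes \O \to \mU^\vee \to 0,
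\end{equation}
and we have $\det \mU^\vee \simeq \O(2)$ and $\Omega_\Sigma \simeq \Lambda^2 \mU$.

A point $z \in \Sigma^\vee$ gives an isotropic subspace $W_z \subset V$, which meets each subspace from the family $\Sigma$ in even dimension. It also gives a section of $\O_\Sigma(1)$, defined up to a scalar, which we again denote by $z$. The square of this section is proportional to the determinant of the pairing
\begin{equation}
\label{eqn: pairing}
W_z \otimes \O_\Sigma \to \mU^\vee.
\end{equation}
For distinct points $z, z' \in \Sigma^\vee$ the intersection $W_z \cap W_{z'}$ has dimension three or one, and in the first case the line through $z$ and $z'$ lies in $\Sigma^\vee$. The group $\Spin(V)$ acts transitively on the ordered pairs of the second kind.

For a six-dimensional subspace $L \subset \Sp^\vee = H^0(\Sigma, \O(1))$, let $X_L \subset \Sigma$ be its zero scheme and put $Z_L = \Sigma^\vee \cap \P(L)$. We call $L$ \emph{transverse} if $X_L$ is smooth of dimension four and $Z_L$ consists of twelve reduced points. By Bertini's theorem the transverse subspaces form a nonempty open subset of $\Gr(6, \Sp^\vee)$. For such $L$ we have $\mathrm{Pic}(X_L) = \Z \cdot \O(1)$ by the Lefschetz theorem, and $\omega_{X_L} \simeq \O(-2)$.

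\begin{theorem}[{\cite[Sec.~6.2]{KuzHyp}; see also \cite{KuzSpinor}}]
\label{thm: kuznetsov}
The collection
\[
\big( \O, \ \mU^\vee, \ \O(1), \ \mU^\vee(1), \ \ldots, \ \O(7), \ \mU^\vee(7) \big)
\]
on $\Sigma$ is exceptional. If $L$ is transverse, there is a semiorthogonal decomposition
\[
\Db(X_L) = \langle \Db(Z_L), \O, \mU^\vee, \O(1), \mU^\vee(1) \rangle.
\]
\end{theorem}

Let us call a bundle on $\Sigma$ \emph{short} if it is a tensor product of at most two factors, each equal to $\mU$ or $\mU^\vee$. The empty product $\O$ is allowed.

\begin{lemma}
\label{lem: cohomology on sigma}
If $G$ is short and $1 \leq j \leq 7$, then $\RGamma(\Sigma, G(-j)) = 0$. Moreover, on $\Sigma$ we have
\[
\RGamma(\mU) = 0, \qquad \RGamma(\mU^\vee \otimes \mU) = \CC, \qquad \RGamma(\mU \otimes \mU) = \CC[-1], \qquad \RGamma(\mU \otimes \mU(1)) = 0.
\]
\end{lemma}

\begin{proof}
The claims about $\O$, $\mU$, $\mU^\vee$ and $\mU^\vee \otimes \mU$ restate the first part of Theorem~\ref{thm: kuznetsov}. Tensoring \eqref{eqn: tautological} with twists of $\mU$ and $\mU^\vee$ gives all the others except the last one.

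For the last one we use the Borel--Weil--Bott theorem. The summands $\mathrm{Sym}^2 \mU(1)$ and $\Lambda^2 \mU(1)$ have highest weights $\frac12(1,1,1,1,-3)$ and $\frac12(1,1,1,-1,-1)$. Adding $\rho = (4,3,2,1,0)$ gives $\frac12(9,7,5,3,-3)$ and $\frac12(9,7,5,1,-1)$. Both are orthogonal to the root $(0,0,0,1,1)$, so both summands are acyclic.
\end{proof}

\section{Exceptional collections and configurations of points}
\label{sec: configurations}

\subsection{The type of a collection}

\begin{definition}
\label{def: type}
Let $A$ be a finite-dimensional vector space, and let $p_1, \ldots, p_m \in \P(A)$. An exceptional collection $(M, T_1, \ldots, T_m, N)$ is \emph{of type} $(A; p_1, \ldots, p_m)$ if
\begin{enumerate}
\item $\RHom(T_i, T_j) = 0$ for all $i \neq j$;
\item $\RHom(M, T_i) = \CC$ and $\RHom(T_i, N) = \CC$ for all $i$;
\item there is an identification $\RHom(M, N) = A$ under which, for every $i$, the composition of nonzero morphisms $M \to T_i \to N$ spans the line $p_i$.
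\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem: type determines category}
Two exceptional collections of the same type, possibly on different varieties, generate equivalent triangulated categories.
\end{lemma}

\begin{proof}
Both collections are strong. Fix a nonzero vector in each line $p_i$. After rescaling the generator of $\Hom(T_i, N)$ we may assume that the composition through $T_i$ equals this vector. These are the only products of two morphisms between distinct members of the collection, so the two endomorphism algebras are isomorphic.
\end{proof}

\begin{remark}
For $m \geq 2$ distinct points on a projective line the endomorphism algebra is Ringel's canonical algebra with all weights equal to two \cite{Ringel}.
\end{remark}

Deleting a point from the configuration corresponds to deleting an object $T_i$. The next lemma shows that a linear projection corresponds to a mutation.

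\begin{lemma}
\label{lem: projection}
Let $(M, T_1, \ldots, T_m, N)$ be an exceptional collection of type $(A; p_1, \ldots, p_m)$. Assume that $p_1 \neq p_2$, and that none of $p_3, \ldots, p_m$ lies on the line through these two points. Put $\bar{A} = A/(p_1 + p_2)$, and let $\bar{p}_i \in \P(\bar{A})$ be the image of $p_i$. Define $M'$ by the triangle
\begin{equation}
\label{eqn: mutated source}
M' \to M \to T_1 \oplus T_2,
\end{equation}
where both components of the second arrow are nonzero. Then $(T_1, T_2, M', T_3, \ldots, T_m, N)$ is an exceptional collection generating the same subcategory as the original one, and the collection $(M', T_3, \ldots, T_m, N)$ is of type $(\bar{A}; \bar{p}_3, \ldots, \bar{p}_m)$.
\end{lemma}

\begin{proof}
For $j = 1, 2$ the map $\RHom(T_1 \oplus T_2, T_j) \to \RHom(M, T_j)$ is an isomorphism, so $\RHom(M', T_j) = 0$. Since also $\RHom(T_j, M) = 0$, we get
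\[
\RHom(M', M') \simeq \RHom(M', M) \simeq \RHom(M, M) = \CC.
\]
The objects $T_3, \ldots, T_m, N$ have no morphisms of any degree to $M$, $T_1$ or $T_2$, and hence none to $M'$. Together with \eqref{eqn: mutated source} this proves the first claim.

For $i \geq 3$, composition with $M' \to M$ gives an isomorphism $\RHom(M, T_i) \simeq \RHom(M', T_i)$. It also identifies $\RHom(M', N)$ with the cone of
\[
\RHom(T_1 \oplus T_2, N) \to \RHom(M, N),
\]
which is the inclusion of $p_1 \oplus p_2$ into $A$. Thus $\RHom(M', N) = \bar{A}$, and the composition $M' \to M \to T_i \to N$ spans $\bar{p}_i$.
\end{proof}

\subsection{Nine points in \texorpdfstring{$\P^3$}{P3}}
\label{ssec: nine points}

Let $A$ be a four-dimensional vector space and let $Q \subset \P(A)$ be a smooth quadric. Denote by $f_1$ and $f_2$ the classes of the two rulings, so that $\O_Q(1) = \O_Q(f_1 + f_2)$. Define a rank three bundle $\mR$ on $Q$ by the exact sequence
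\begin{equation}
\label{eqn: euler}
0 \to \O_Q(-1) \to A \otimes \O_Q \to \mR \to 0.
\end{equation}
The pair $(\O_Q(-1), \O_Q)$ is exceptional with $\RHom(\O_Q(-1), \O_Q) = A^\vee$, and $(\O_Q, \mR)$ is its mutation. In particular,
\begin{equation}
\label{eqn: properties of R}
\RHom(\mR, \mR) = \CC, \qquad \RGamma(\mR) = A, \qquad \RGamma(\mR^\vee) = 0.
\end{equation}

\begin{lemma}
\label{lem: collection on the surface}
Let $\pi\colon S \to Q$ be the blow-up of distinct points $p_1, \ldots, p_9 \in Q$, with exceptional curves $C_1, \ldots, C_9$. Then
\[
\big( \O_S, \ \O_S(C_1), \ \ldots, \ \O_S(C_9), \ \pi^*\mR \big)
\]
is an exceptional collection of type $(A; p_1, \ldots, p_9)$. It generates $\langle \O_S(f_1), \O_S(f_2) \rangle^\perp$.
\end{lemma}

\begin{proof}
We have $R\pi_*\O_S(C_i) = \O_Q$ and $R\pi_*\O_S(-C_i) = R\pi_*\O_S(C_j - C_i) = \mI_{p_i}$ for $j \neq i$. The ideal sheaf $\mI_{p_i}$ is acyclic. Together with \eqref{eqn: properties of R} this shows that the collection is exceptional, that the bundles $\O_S(C_i)$ are pairwise orthogonal, and that
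\[
\RHom(\O_S, \O_S(C_i)) = \CC, \qquad \RHom(\O_S, \pi^*\mR) = A.
\]
The evaluation of sections of $\mR$ at $p_i$ is the quotient map $A \to A/p_i$. Hence composition with $\O_S \to \O_S(C_i)$ identifies $\RHom(\O_S(C_i), \pi^*\mR) = \RGamma(\mI_{p_i} \otimes \mR)$ with the line $p_i \subset A$. So the type is as stated.

The collection $(\O, \O(f_1), \O(f_2), \O(1))$ on $Q$ is full, and $\omega_Q = \O(-2)$. Therefore the collection $(\O(-1), \O, \O(f_1), \O(f_2))$ is full as well, and Orlov's blow-up formula \cite{Orlov} gives
\[
\langle \O_S(f_1), \O_S(f_2) \rangle^\perp = \langle \O_{C_1}(-1), \ldots, \O_{C_9}(-1), \pi^*\O_Q(-1), \O_S \rangle.
\]
By \eqref{eqn: euler} and the sequences $0 \to \O_S \to \O_S(C_i) \to \O_{C_i}(-1) \to 0$, our collection generates the right hand side.
\end{proof}

The surface $S$ in this lemma is also a blow-up of the plane, and we need to compare the two notions of general position. Fix $Q$ and $p_9 \in Q$. The projection from $p_9$ contracts the two lines of $Q$ through $p_9$ to points $x_9, x_{10} \in \P^2$. It identifies the complement $Q^\circ$ of these lines with the complement of the line through $x_9$ and $x_{10}$. If $p_1, \ldots, p_8 \in Q^\circ$ have images $x_1, \ldots, x_8$, then $S$ is the blow-up of $\P^2$ in $x_1, \ldots, x_{10}$, and with a suitable numbering
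\begin{equation}
\label{eqn: rulings}
f_1 = h - e_9, \qquad f_2 = h - e_{10}.
\end{equation}
Consider the two maps
\begin{equation}
\label{eqn: two slices}
\PGL(A) \times (Q^\circ)^8 \to \P(A)^9, \qquad \PGL(3) \times (Q^\circ)^8 \to (\P^2)^{10}
\end{equation}
which translate the tuples $(p_i)$ and $(x_i)$ by a group element. The first is dominant because nine general points lie on a smooth quadric and all pointed smooth quadrics are projectively equivalent. The second is dominant because $\PGL(3)$ is transitive on pairs of distinct points. Thus, up to projective equivalence, nine general points in $\P^3$ give ten general points in $\P^2$, and conversely.

\begin{proposition}
\label{prop: nine points}
Let $p_1, \ldots, p_9 \in \P(A) = \P^3$ be general points, and let $S$ be the corresponding blow-up of $\P^2$. If a category $\mA$ is generated by an exceptional collection of type $(A; p_1, \ldots, p_9)$ on any smooth projective variety, then $\mA$ has a semiorthogonal decomposition into a copy of $\mP_S$ and eleven exceptional objects.
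\end{proposition}

\begin{proof}
By Lemmas~\ref{lem: type determines category} and~\ref{lem: collection on the surface} we may assume that $\mA = \langle \O_S(f_1), \O_S(f_2) \rangle^\perp$. By the discussion above Theorem~\ref{thm: krah} applies to $S$, so
\[
\Db(S) = \langle \mP_S, \O, \O(D_1), \ldots, \O(D_{10}), \O(F), \O(2F) \rangle.
\]
Move the last two line bundles to the front, which twists them by $K$. Then mutate $\mP_S$ to the left past them, and twist the whole decomposition by $\O(h - 2K)$. The result is
\[
\Db(S) = \langle \mP', \O(5K), \O(11K - h), \O(h - 2K), \O(h - e_1), \ldots, \O(h - e_{10}) \rangle
\]
with $\mP' \simeq \mP_S$. By \eqref{eqn: rulings} the last two line bundles here are $\O_S(f_1)$ and $\O_S(f_2)$. The remaining components therefore form a semiorthogonal decomposition of $\mA$.
\end{proof}

\section{Vector bundles on Mukai fourfolds of genus seven}
\label{sec: bundles}

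\subsection{Overview}

\begin{setting}
\label{set: fourfold}
In this section $L \subset \Sp^\vee$ is a transverse six-dimensional subspace. We write $X = X_L$ and $Z = Z_L = \{ z_1, \ldots, z_{12} \} \subset \P(L)$, with an arbitrary numbering. We keep the notation $\mU$ for the restriction of the tautological bundle to $X$.
\end{setting}

In Theorem~\ref{thm: kuznetsov} the set $Z$ appears as an abstract finite scheme. We will recover its position in $\P(L)$ from the morphisms between tautological bundles.

\begin{proposition}
\label{prop: collection on the fourfold}
In Setting~\textup{\ref{set: fourfold}} there are rank two bundles $\mE_z$ on $X$, for $z \in Z$, such that
\begin{equation}
\label{eqn: full collection}
\big( \O(-1), \ \mU^\vee(-1), \ \mE_{z_1}, \ \ldots, \ \mE_{z_{12}}, \ \mU, \ \O \big)
\end{equation}
is a full exceptional collection, and $(\mU^\vee(-1), \mE_{z_1}, \ldots, \mE_{z_{12}}, \mU)$ is of type $(L; z_1, \ldots, z_{12})$.
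\end{proposition}

The space $L$ enters through the conormal sequence of $X$ in $\Sigma$. Since $X$ is smooth of codimension six, the differentials of its equations give an embedding of vector bundles $L \otimes \O_X \to \Omega_\Sigma(1)|_X = \Lambda^2\mU(1)$. On global sections we obtain an injective linear map
\begin{equation}
\label{eqn: differential}
d\colon L \to H^0(X, \Lambda^2\mU(1)) \subset \Hom_X(\mU^\vee(-1), \mU),
\end{equation}
and for every nonzero $z \in L$ the section $dz$ is nowhere zero. We show in Subsection~\ref{ssec: rank two} that for $z \in Z$ the morphism $dz$ has rank two everywhere, and $\mE_z$ is its image. The necessary cohomology is computed in Subsection~\ref{ssec: cohomology}.

\subsection{The rank two bundles}
\label{ssec: rank two}

For $z \in Z$ let $H_z \subset \Sigma$ be the hyperplane section $\{ z = 0 \}$, and let $\mC_z$ be the cokernel of the injective morphism of sheaves \eqref{eqn: pairing}. It is supported on $H_z$.

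\begin{lemma}
\label{lem: rank two bundles}
Let $z \in Z$. In a neighborhood of $X$ the sheaf $\mC_z$ is a vector bundle of rank two on $H_z$. The intersection $\mE_z := \mU \cap (W_z \otimes \O_X)$ is a rank two subbundle of $\mU$ on $X$, with $\mE_z^\vee \simeq \mC_z|_X$, and there is an exact sequence
\begin{equation}
\label{eqn: four terms}
0 \to \mE_z \to W_z \otimes \O_X \to \mU^\vee \to \mE_z^\vee \to 0.
\end{equation}
The section $dz$ trivializes the line subbundle $\Lambda^2\mE_z(1) \subset \Lambda^2\mU(1)$. In particular $\mE_z^\vee \simeq \mE_z(1)$, and the morphism $dz\colon \mU^\vee(-1) \to \mU$ factors through $\mE_z$.
\end{lemma}

\begin{proof}
Let $U \subset V$ be the isotropic subspace given by a point of $X$, and let $k = \dim(U \cap W_z)$. This number is even, and it is positive since $X \subset H_z$. Choose a basis $u_1, \ldots, u_5$ of $U$ and the dual basis $v_1, \ldots, v_5$ of a complementary isotropic subspace so that
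\[
W_z = \langle u_1, \ldots, u_k, v_{k+1}, \ldots, v_5 \rangle.
\]
A neighborhood of $U$ in $\Sigma$ is parametrized by the skew-symmetric matrices $(a_{ij})$, with $\mU$ spanned by the vectors $u_i + \sum_j a_{ij}v_j$. In this chart elementary row operations turn \eqref{eqn: pairing} into the direct sum of an identity matrix and the block $(a_{ij})_{i,j \leq k}$. Hence $z$ equals the Pfaffian of this block, up to a unit.

If $k = 4$, the Pfaffian has zero differential at the origin. But $dz$ is nowhere zero on $X$, so $k = 2$. Then $H_z$ is locally given by $a_{12} = 0$, and $\mC_z$ is locally isomorphic to $(\O/a_{12})^{\oplus 2}$. The pairing between $W_z \otimes \O_X$ and $\mU$ has constant rank three, and its kernel on either side is $\mE_z$. This gives \eqref{eqn: four terms}. Finally, under the identification of the cotangent space at $U$ with $\Lambda^2U$, the covector $da_{12}$ becomes $u_1 \wedge u_2$, which spans $\Lambda^2(U \cap W_z)$.
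\end{proof}

\subsection{Computation of cohomology}
\label{ssec: cohomology}

\begin{lemma}
\label{lem: cohomology on X}
Let $z$ and $z'$ be distinct points of $Z$.
\begin{enumerate}
\item If $G$ is short, then $\RGamma(X, G(-1)) = 0$ and $\RGamma(X, G) \simeq \RGamma(\Sigma, G)$.
\item $\RGamma(X, \mU \otimes \mU(1)) = \CC^6$.
\item $\RGamma(X, \mE_z^\vee(-k)) = 0$ and $\RGamma(X, \mE_z^\vee \otimes \mU^\vee(-k)) = 0$ for $k = 1, 2$.
\item $\RGamma(X, \mE_z^\vee \otimes \mU) = \CC$.
\item $\RGamma(X, \mE_z^\vee \otimes \mE_{z'}^\vee(-1)) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $L' \subset L$ let $\mathrm{Kos}(L')$ be the Koszul complex on $\Sigma$, with the term $\Lambda^jL' \otimes \O(-j)$ in degree $-j$. Any basis of $L$ is a regular sequence at each point of $X$. In every case we resolve the sheaf in question on $\Sigma$ and apply Lemma~\ref{lem: cohomology on sigma} to the terms.

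The complex $\mathrm{Kos}(L)$ resolves $\O_X$ and involves the twists by $\O(-j)$ for $0 \leq j \leq 6$. This proves (1). After tensoring it with $\mU \otimes \mU(1)$, the only term with nonzero cohomology is $L \otimes \mU \otimes \mU$. It sits in degree $-1$ and has cohomology $L[-1]$, which proves (2).

Let $L' \subset L$ be a complement to the line $z$. Consider the complex
\[
[W_z \otimes \O \to \mU^\vee] \otimes \mathrm{Kos}(L'),
\]
with $\mU^\vee$ in degree zero. It is exact away from $X$. Near $X$ the first factor resolves a vector bundle on $H_z$, and a basis of $L'$ is a regular sequence on $H_z$. So the complex resolves $\mC_z|_X = \mE_z^\vee$. Its terms are sums of the bundles $\O(-j)$ and $\mU^\vee(-j)$ with $0 \leq j \leq 5$. Tensoring with $\O(-k)$ or $\mU^\vee(-k)$ makes all of them acyclic, since $1 \leq j + k \leq 7$. This proves (3). Tensoring with $\mU$ makes all of them acyclic except $\mU^\vee \otimes \mU$ in degree zero, which proves (4).

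Let $L'' \subset L$ be a complement to the span of $z$ and $z'$. For the same reason as above,
\[
[W_z \otimes \O \to \mU^\vee] \otimes [W_{z'} \otimes \O \to \mU^\vee] \otimes \mathrm{Kos}(L'')
\]
resolves $\mE_z^\vee \otimes \mE_{z'}^\vee$. Its terms are sums of bundles $G(-j)$ with $G$ short and $0 \leq j \leq 4$, and (5) follows.
\end{proof}

\begin{lemma}
\label{lem: exceptional}
For every $z \in Z$ the bundle $\mE_z$ is exceptional.
\end{lemma}

\begin{proof}
Write $\mE = \mE_z$, and tensor \eqref{eqn: four terms} with $\mE^\vee(-k)$ for $k = 1, 2$. The two middle terms become acyclic by Lemma~\ref{lem: cohomology on X}(3). Since $\mE^\vee \simeq \mE(1)$, we obtain isomorphisms
\[
H^i(X, \mE \otimes \mE^\vee) \simeq H^{i+2}(X, \mE \otimes \mE^\vee(-1)) \simeq H^{i+4}(X, \mE \otimes \mE^\vee(-2)).
\]
The last group vanishes for $i > 0$ because $\dim X = 4$. The space $\Hom(\mE, \mE)$ embeds into $\Hom(\mE, \mU)$, which is one-dimensional by Lemma~\ref{lem: cohomology on X}(4).
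\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop: collection on the fourfold}}]
The numbers below refer to the parts of Lemma~\ref{lem: cohomology on X}. By (1) and Lemma~\ref{lem: cohomology on sigma} we have $\RGamma(X, \O) = \RGamma(X, \mU^\vee \otimes \mU) = \CC$, while the bundles
\[
\mU, \qquad \O(-1), \qquad \mU^\vee(-1), \qquad \mU^\vee \otimes \mU^\vee(-1)
\]
are acyclic on $X$. This says that $(\O(-1), \mU^\vee(-1), \mU, \O)$ is an exceptional collection. Using the isomorphism $\mE_z \simeq \mE_z^\vee(-1)$, we get from (3), (4) and (5) that
\begin{align*}
\RHom(\mE_z, \O(-1)) &\simeq \RHom(\O, \mE_z) = 0, \\
\RHom(\mE_z, \mU^\vee(-1)) &\simeq \RHom(\mU, \mE_z) = 0, \\
\RHom(\mU^\vee(-1), \mE_z) &\simeq \RHom(\mE_z, \mU) = \CC,
\end{align*}
and that $\RHom(\mE_z, \mE_{z'}) = 0$ for $z \neq z'$. With Lemma~\ref{lem: exceptional} this shows that \eqref{eqn: full collection} is exceptional and that the first two conditions of Definition~\ref{def: type} hold.

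By (2) the injective map \eqref{eqn: differential} identifies $L$ with $\RHom(\mU^\vee(-1), \mU)$. For $z \in Z$ the nonzero morphism $dz$ factors through $\mE_z$ by Lemma~\ref{lem: rank two bundles}. Hence the composition through $\mE_z$ spans the line $z$, and the third condition holds too.

It remains to prove fullness. Move the first two objects of \eqref{eqn: full collection} to the end, which twists them by $\omega_X^\vee = \O(2)$, and replace the pair $(\mU, \O)$ by $(\O, \mU^\vee)$ using \eqref{eqn: tautological}. Neither operation affects fullness. We obtain the exceptional collection
\[
\big( \mE_{z_1}, \ \ldots, \ \mE_{z_{12}}, \ \O, \ \mU^\vee, \ \O(1), \ \mU^\vee(1) \big).
\]
So the bundles $\mE_z$ lie in the component $\Db(Z)$ from Theorem~\ref{thm: kuznetsov}. An exceptional object of $\Db(Z)$ is a shift of the structure sheaf of a point, and orthogonal exceptional objects are supported at different points. Thus the twelve bundles $\mE_z$ generate this component.
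\end{proof}

\section{Projections of the dual linear section}
\label{sec: projections}

The twelve points of $Z_L$ are far from general in $\P^5$. The subspaces $L$ depend on $60 - 45 = 15$ parameters up to the action of $\Spin(V)$, whereas twelve points in $\P^5$ have $25$ moduli. In this section we show that they nevertheless produce nine general points in $\P^3$.

Fix a four-dimensional vector space $A$. We say that a tuple $(p_1, \ldots, p_9) \in \P(A)^9$ \emph{comes from} a transverse subspace $L$ if there are a numbering $Z_L = \{ z_1, \ldots, z_{12} \}$ and an isomorphism $L/(z_1 + z_2) \simeq A$ such that none of $z_3, \ldots, z_{12}$ lies on the line through $z_1$ and $z_2$, and the points $z_3, \ldots, z_{11}$ project to $p_1, \ldots, p_9$.

\begin{proposition}
\label{prop: general position}
Let $Y \subset \P(A)^9$ be a nonempty open subset. Then for a general $L \in \Gr(6, \Sp^\vee)$ some tuple in $Y$ comes from $L$. Conversely, a general tuple in $\P(A)^9$ comes from some transverse subspace.
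\end{proposition}

\begin{remark}
This is closely related to Petrakiev's theorem \cite{Pet} that a general self-associated set of twelve points in $\P^5$ is a linear section of the spinor tenfold. The argument below does not use that theorem.
\end{remark}

\subsection{Ten points on a quadric}

Let $Q \subset \P(A)$ and $\mR$ be as in Subsection~\ref{ssec: nine points}, and fix a volume form on $A$. The Koszul complex given by the exterior product with the tautological vector $x \in A$ breaks into \eqref{eqn: euler}, suitably twisted, and the two exact sequences
\begin{gather}
0 \to \mR(-2) \to \Lambda^2A \otimes \O_Q(-1) \to \mR^\vee \to 0, \label{eqn: koszul one} \\
0 \to \mR^\vee \to \Lambda^3A \otimes \O_Q \to \Lambda^4A \otimes \O_Q(1) \to 0. \label{eqn: koszul two}
\end{gather}
Put $\mF = \O_Q(-1) \oplus \O_Q(-2)$.

\begin{lemma}
\label{lem: ten points}
For a general morphism $\varphi\colon \mF \to \mR^\vee$ both components are nowhere zero, and the degeneracy scheme $\Gamma_\varphi \subset Q$ consists of ten reduced points. The rational map
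\[
\Hom(\mF, \mR^\vee) \dashrightarrow \Hilb^{10}(Q), \qquad \varphi \mapsto \Gamma_\varphi,
\]
is dominant.
\end{lemma}

\begin{proof}
By \eqref{eqn: koszul one} the rank three bundles $\mR^\vee(1)$ and $\mR^\vee(2)$ are globally generated. Hence their general sections have no zeros on the surface $Q$, and by Bertini's theorem for degeneracy loci $\Gamma = \Gamma_\varphi$ is finite and reduced. The Hilbert--Burch theorem gives an exact sequence
\begin{equation}
\label{eqn: hilbert-burch}
0 \to \mF \xrightarrow{\varphi} \mR^\vee \to \mI_\Gamma(2) \to 0,
\end{equation}
where the twist is found by comparing determinants. Since $\chi(\mR^\vee) = 0$, $\chi(\mF) = 1$ and $\chi(\O_Q(2)) = 9$, the length of $\Gamma$ is ten.

The Hilbert scheme is smooth and irreducible, so it suffices to prove that the differential of our map at $\varphi$ is surjective. Put $I = \mI_\Gamma(2)$. The tangent space to the Hilbert scheme is $\Hom(\mI_\Gamma, \O_\Gamma)$. The map from it to $\Ext^1(I, I)$, which sends a deformation of a subscheme to the deformation of its ideal sheaf, is injective because $\Hom(\mI_\Gamma, \mI_\Gamma) = \Hom(\mI_\Gamma, \O_Q)$. It is therefore enough to show that every first-order deformation of the sheaf $I$ is induced by a deformation of $\varphi$.

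The map sending a deformation of $\varphi$ to the deformation of its cokernel is, up to sign, the composition
\[
\Hom(\mF, \mR^\vee) \to \Hom(\mF, I) \to \Ext^1(I, I)
\]
of maps induced by \eqref{eqn: hilbert-burch}. The first arrow is surjective since $\Ext^1(\mF, \mF) = 0$. The cokernel of the second arrow embeds into $\Ext^1(\mR^\vee, I)$, which fits into an exact sequence
\[
\Ext^1(\mR^\vee, \mR^\vee) \to \Ext^1(\mR^\vee, I) \to \Ext^2(\mR^\vee, \mF).
\]
The left term vanishes by \eqref{eqn: properties of R}. The right term is Serre dual to $H^0(\mR^\vee(-1)) \oplus H^0(\mR^\vee)$, and so it vanishes by \eqref{eqn: properties of R} as well.
\end{proof}

\subsection{Lifting the points to the spinor tenfold}

We use the standard parametrization of pure spinors. For the five-dimensional space $A \oplus \CC e$ there is an identification of $\Sp^\vee$ with $\Lambda^{\mathrm{even}}(A \oplus \CC e)$ under which $\Sigma^\vee$ is the closure of the set of points
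\[
\big[\, 1 + \eta + \tfrac12 \eta \wedge \eta \,\big], \qquad \eta \in \Lambda^2(A \oplus \CC e).
\]
The natural action of $\GL(A)$ on $\P(\Sp^\vee)$ is induced by elements of $\Spin(V)$. Write a vector of $\Sp^\vee$ as
\[
a + \theta + b + (x + \xi) \wedge e, \qquad a \in \CC, \quad \theta \in \Lambda^2A, \quad b \in \Lambda^4A, \quad x \in A, \quad \xi \in \Lambda^3A.
\]
If $a \neq 0$, this vector gives a point of $\Sigma^\vee$ exactly when
\begin{equation}
\label{eqn: pure spinors}
2ab = \theta \wedge \theta, \qquad a\xi = \theta \wedge x.
\end{equation}
Let $z_1 = \Lambda^0A$ and $z_2 = \Lambda^4A$. Both are points of $\Sigma^\vee$, the second being the limit as $t \to \infty$ of the points with $\eta = t\theta$ and $\theta$ nondegenerate. By \eqref{eqn: pure spinors} the line through them is not contained in $\Sigma^\vee$.

To a pair of linear maps $\alpha\colon A \to \Lambda^2A$ and $\beta\colon A \to \Lambda^3A$ we associate the six-dimensional subspace
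\[
L_{\alpha,\beta} = \big\{\, a + \alpha(x) + b + (x + \beta(x)) \wedge e \ \big| \ a \in \CC, \ b \in \Lambda^4A, \ x \in A \,\big\} \subset \Sp^\vee.
\]
It contains $z_1$ and $z_2$, and the coordinate $x$ identifies $L_{\alpha,\beta}/(z_1 + z_2)$ with $A$. Let $\Pi$ be the vector space of those pairs $(\alpha, \beta)$ for which the quadratic form $x \wedge \beta(x)$ vanishes on $Q$.

\begin{lemma}
\label{lem: slice is dense}
The map $\Spin(V) \times \Pi \to \Gr(6, \Sp^\vee)$ given by $(g, \alpha, \beta) \mapsto g L_{\alpha,\beta}$ is dominant.
\end{lemma}

\begin{proof}
If $L$ is transverse, the line through two points of $Z_L$ is not contained in $\Sigma^\vee$, since $Z_L$ is finite. By Subsection~\ref{ssec: spinor} some translate of $L$ then contains $z_1$ and $z_2$. The subspaces containing $z_1$ and $z_2$ form a Grassmannian $\Gr(4, 14)$, and the subspaces $L_{\alpha,\beta}$ with arbitrary $\alpha$ and $\beta$ form a dense affine chart in it. For general $\beta$ the form $x \wedge \beta(x)$ defines a smooth quadric, which can be moved to $Q$ by an element of $\GL(A)$.
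\end{proof}

For $(\alpha, \beta) \in \Pi$ and $[x] \in Q$, both $\beta(x)$ and $\alpha(x) \wedge x$ are killed by the exterior product with $x$. By \eqref{eqn: koszul two} they define a morphism
\[
\varphi_{\alpha,\beta} = \big( \beta(x), \ \alpha(x) \wedge x \big) \colon \ \mF \to \mR^\vee.
\]

\begin{lemma}
\label{lem: all morphisms}
The linear map $\Pi \to \Hom(\mF, \mR^\vee)$ given by $(\alpha, \beta) \mapsto \varphi_{\alpha,\beta}$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{eqn: koszul two}, a section of $\mR^\vee(1)$ is the same as a linear map $\beta$ such that $x \wedge \beta(x)$ vanishes on $Q$. The map $\alpha \mapsto \alpha(x) \wedge x$ is the map $H^0(\Lambda^2A \otimes \O_Q(1)) \to H^0(\mR^\vee(2))$ induced by \eqref{eqn: koszul one}, and it is surjective because $H^1(\mR) = 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop: general position}}]
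Transversality is an open condition, invariant under $\Spin(V)$. So by Lemmas~\ref{lem: ten points}, \ref{lem: slice is dense} and~\ref{lem: all morphisms} there is a nonempty open subset $\Pi^\circ \subset \Pi$ on which $L_{\alpha,\beta}$ is transverse, both components of $\varphi_{\alpha,\beta}$ are nowhere zero, and the degeneracy scheme $\Gamma$ of $\varphi_{\alpha,\beta}$ consists of ten reduced points. Moreover, the resulting map $\Pi^\circ \to \Hilb^{10}(Q)$ is dominant.

Take $(\alpha, \beta) \in \Pi^\circ$ and $[x] \in \Gamma$. The vectors $\alpha(x) \wedge x$ and $\beta(x)$ are nonzero and proportional, so $\alpha(x) \wedge x = a\beta(x)$ for some $a \neq 0$. The vector
\[
a + \alpha(x) + \tfrac{1}{2a}\, \alpha(x) \wedge \alpha(x) + (x + \beta(x)) \wedge e
\]
lies in $L = L_{\alpha,\beta}$ and satisfies \eqref{eqn: pure spinors}. It gives a point of $Z_L$ which is not on the line through $z_1$ and $z_2$ and which projects to $[x]$. The ten points obtained in this way, together with $z_1$ and $z_2$, exhaust $Z_L$. Hence any nine distinct points of $\Gamma$, in any order, form a tuple coming from $L$.

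Nine general points of $\P(A)$ lie on a smooth quadric, so the $\PGL(A)$-translates of $Q^9$ are dense in $\P(A)^9$. The property of coming from a given subspace is invariant under $\PGL(A)$. The second claim now follows from the dominance of $\Pi^\circ \to \Hilb^{10}(Q)$.

For the first claim we may assume that $Y$ is $\PGL(A)$-invariant, and then $Y \cap Q^9$ is a nonempty open subset of $Q^9$. By dominance, there is a nonempty open subset $\Pi' \subset \Pi^\circ$ on which some nine points of $\Gamma$ form a tuple in $Y$. This tuple comes from every translate of $L_{\alpha,\beta}$. By Lemma~\ref{lem: slice is dense} and Chevalley's theorem, the image of $\Spin(V) \times \Pi'$ contains a nonempty open subset of $\Gr(6, \Sp^\vee)$.
\end{proof}

\section{Existence of phantoms}
\label{sec: phantoms}

\begin{proof}[Proof of Theorem~\textup{\ref{thm: main}}]
Let $Y \subset \P(A)^9$ be a nonempty open subset on which Proposition~\ref{prop: nine points} holds. By Proposition~\ref{prop: general position}, a general $L$ is transverse and some tuple $(p_1, \ldots, p_9) \in Y$ comes from it. Put $X = X_L$ and number the points of $Z_L$ accordingly.

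Proposition~\ref{prop: collection on the fourfold} gives the full exceptional collection \eqref{eqn: full collection} of length sixteen. Applying Lemma~\ref{lem: projection} to its fourteen middle terms, we get
\[
\Db(X) = \langle \O(-1), \mE_{z_1}, \mE_{z_2}, M', \mE_{z_3}, \ldots, \mE_{z_{12}}, \mU, \O \rangle.
\]
The subcollection $(M', \mE_{z_3}, \ldots, \mE_{z_{11}}, \mU)$ is of type $(A; p_1, \ldots, p_9)$. Let $\mA$ be the subcategory it generates. Mutating $\mE_{z_{12}}$ to the right past $\mU$ gives
\[
\Db(X) = \langle \O(-1), \mE_{z_1}, \mE_{z_2}, \mA, \mU/\mE_{z_{12}}, \O \rangle.
\]
By Proposition~\ref{prop: nine points}, the category $\mA$ decomposes into a copy of Krah's phantom $\mP_S$ and eleven exceptional objects. After mutating this copy to the far left we obtain
\[
\Db(X) = \langle \mP, G_1, \ldots, G_{16} \rangle,
\]
with $3 + 11 + 2 = 16$ exceptional objects and $\mP \simeq \mP_S \neq 0$. By additivity $K_0(\mP)$ and $\mathrm{HH}_\bullet(\mP)$ vanish, so $\mP$ is a phantom.

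For the converse, recall from \eqref{eqn: two slices} that ten general points in $\P^2$ correspond to a general tuple in $\P(A)^9$. Such a tuple lies in $Y$ and comes from a transverse subspace $L$ by the second part of Proposition~\ref{prop: general position}. The argument above then applies to $X_L$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor: dimension}}]
The upper bound is Theorem~\ref{thm: main}. The only smooth Fano varieties of Picard rank one in dimension at most two are $\P^1$ and $\P^2$. On $\P^1$ every object is the sum of its shifted cohomology sheaves, so a nonzero admissible subcategory contains a nonzero sheaf, whose class in $K_0$ is nonzero. On $\P^2$ every admissible subcategory is generated by an exceptional collection, by a theorem of Pirozhkov \cite{Pir}.
\end{proof}

We do not know whether the answer in Corollary~\ref{cor: dimension} is three or four. The construction above cannot decide this: it needs an exceptional collection of length eleven, while the numerical Grothendieck group of a Fano threefold of Picard rank one has rank four. We also do not know whether every Mukai fourfold of genus seven contains a phantom, since Theorem~\ref{thm: krah} only covers points in general position.

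\end{document}
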